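# Optimal Transport on the Sphere Without Slicing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sliced Wasserstein distances on the sphere were introduced as cheap substitutes for the geodesic Wasserstein distance. We show that at high accuracy the substitutes are the more expensive quantities. For $p\in\{1,2\}$ and arbitrary $n$-point measures on the 2-sphere, we compute $W_p$, a transport plan and a dual certificate in time almost linear in $n$ and polylogarithmic in the inverse accuracy. The same bound holds for every $p>1$ and on spheres of every dimension if the nodes do not cluster. In contrast, evaluating the vertical or the semicircular sliced distance to inverse polynomial accuracy requires essentially quadratic time, unless the 3SUM hypothesis fails. The algorithms rest on sparse constant-factor approximations of the reduced cost matrix. The lower bound rests on a Hlawka-type inequality for transport on the line.

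## 1 Introduction

Quellmalz, Beinert and Steidl [1] developed two sliced Wasserstein distances on $\mathbb S^2$, based on vertical slices and on semicircles; see also [2, 3]. The motivation is computational. Transport on the line reduces to sorting, whereas the reference barycenter in [1], on 4050 nodes, took a linear programming solver 33 hours. This raises the question whether spherical transport is inherently more expensive than its sliced versions. At high accuracy, we find the opposite.

For geodesic costs, the best high-accuracy bounds we know in the literature come from general flow algorithms on the full cost matrix, and they are quadratic in the number $n$ of nodes [4, 5]. In the Euclidean plane, matchings can be computed to high accuracy in time $\tilde O(n^{3/2})$ [6], and general transport problems in time $\tilde O(n^2)$ [7]; see [8] for a recent account. Near-linear approximation schemes such as [9] depend polynomially on the inverse accuracy. For measures on grids, there are sparse multiscale solvers [10] and reduced flow networks for separable costs [11].

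**Main contributions**

- For $p\in\{1,2\}$ and arbitrary nodes on $\mathbb S^2$, we solve the geodesic transport problem to accuracy $\varepsilon$ in time $n^{1+\delta}\operatorname{polylog}(1/\varepsilon)$ for every $\delta>0$ (Theorem 4.1). This also yields the Wasserstein interpolation that is approximated by slicing in [1].
- We obtain the same bound for every $p>1$ and in every dimension if the nodes are spread out, as quasi-uniform meshes and samples from bounded densities are (Theorem 5.1).
- Under the 3SUM hypothesis, neither sliced distance of [1] can be evaluated to inverse polynomial accuracy in time $n^{2-\delta}$ (Theorem 6.1).

These results are asymptotic. The algorithms call the minimum-cost flow solver of [5] and have not been implemented. The lower bound does not affect the use of a few slices at low accuracy. Clustered nodes with $p\notin\{1,2\}$ are not covered.

We draw on several known ideas. Improving dual potentials by approximate solves is in the spirit of cost scaling and boosting [12]. Bicliques are used to compress geometric flow problems in [13]. Section 4 combines Clarkson's random sampling [14], well-separated pairs [15] and Loeper's maximum principle [16, 17], and its dyadic boxes play the role of Macbeath regions [18]. Section 5 uses a variant of Mather's shortening argument [19, Chap. 8]. Section 6 starts from the collinearity problem of Gajentaan and Overmars [20].

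**Outline of the Paper.** Section 2 collects notation and the cited tools. Section 3 reduces transport to the construction of sparse covers. Sections 4 and 5 construct such covers. Section 6 treats the sliced distances. Two technical proofs are given in the appendices.

## 2 Preliminaries

### 2.1 Measures and Optimal Transport

Let $d$ be the geodesic distance on the unit sphere $\mathbb S^D\subset\mathbb R^{D+1}$. The dimension $D\ge2$ and a rational exponent $p\ge1$ are fixed. We consider probability measures
$$\mu=\sum_{i=1}^n a_i\delta_{x_i},\qquad \nu=\sum_{j=1}^n b_j\delta_{y_j},\qquad a_i,b_j\in\tfrac1U\mathbb N_0,$$
with $n\geq 2$, and costs $c_{ij}=d(x_i,y_j)^p$. A *plan* is a nonnegative matrix $M$ with row sums $a$ and column sums $b$, and $W_p^p(\mu,\nu)=\min_M\langle c,M\rangle$.

Potentials $u,v\in\mathbb Q^n$ are *feasible* if all *reduced costs*
$$r_{ij}=c_{ij}-u_i-v_j$$
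are nonnegative. Every plan satisfies $\langle r,M\rangle=\langle c,M\rangle-\langle a,u\rangle-\langle b,v\rangle$. An *$\varepsilon$-solution* consists of a plan $M$, listed by its nonzero entries, and feasible potentials with $\langle r,M\rangle\le\varepsilon$. In particular, it determines $W_p^p$ up to $\varepsilon$.

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\mathcal S_\psi(\xi)=\xi_1\cos\psi+\xi_2\sin\psi$. For $z\in\mathbb S^2$, let $\mathcal A_z\colon\mathbb S^2\to\mathbb T$ be the azimuth about $z$. The sliced distances of [1] are
$$\mathrm{VSW}_p^p(\mu,\nu)=\int_{\mathbb T}W_p^p\big((\mathcal S_\psi)_\#\mu,(\mathcal S_\psi)_\#\nu\big)\,\mathrm d\psi,\qquad
\mathrm{SSW}_p^p(\mu,\nu)=\int_{\mathbb S^2}W_p^p\big((\mathcal A_z)_\#\mu,(\mathcal A_z)_\#\nu\big)\,\mathrm dz,$$
where $\mathrm dz$ is the surface measure.

We use the following strong form of Loeper's maximum principle.

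**(F1)** For all $y,y'\in\mathbb S^2$, the function $q\mapsto d(\exp_y q,y')^2-|q|^2$ is concave on the disc $|q|\le\pi$ of the tangent plane at $y$ [17, Thm. 1.2, Cor. 2.11, Rem. 3.4].

### 2.2 Model of Computation

Nodes are given by nonzero rational vectors, which are understood to be normalized. The integer $L\ge\log_2(nU/\varepsilon)$ also bounds the bit lengths of their coordinates. We write $\operatorname{poly}(L)$ for $L^{O(1)}$.

A task is solved in *almost linear time* if, for every $\delta>0$, there are a constant $C$ and a randomized algorithm that solves it with probability at least $1-2^{-L}$ in $O(n^{1+\delta}L^C)$ bit operations. Replacing $L$ by a multiple makes the failure probability small enough for union bounds. We need two algorithmic results.

**(F2)** Consider a network with $m$ arcs and integral costs, capacities and demands of length $\operatorname{poly}(L)$. An integral minimum-cost flow can be computed with high probability in time $m^{1+o(1)}\operatorname{poly}(L)$ [5, Thm. 1.1]. Optimal node potentials are shortest path distances in the residual network and are found within the same time [21]. They certify the flow, so failed runs can be repeated.

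**(F3)** Consider a first-order formula over $\mathbb R$ with $O(1)$ variables, whose length, degrees and coefficient lengths are $\operatorname{poly}(L)$. Its quantifiers can be eliminated in time $\operatorname{poly}(L)$. With one free variable, the result is a union of $\operatorname{poly}(L)$ intervals, whose endpoints can be compared with rationals in polynomial time [22, Chap. 11].

## 3 Sparse Covers of Reduced Costs

Fix feasible potentials and a power of two $\eta\in(0,1)$.

**Definition 3.1.** A *$(K,\eta)$-cover* is a finite family of *hubs* $z$. Each hub has index sets $A_z,B_z$ and nonnegative rational labels $\alpha_{iz}$, $i\in A_z$, and $\beta_{zj}$, $j\in B_z$, such that

1. $r_{ij}\le\alpha_{iz}+\beta_{zj}$ for all $z$, $i\in A_z$ and $j\in B_z$;
2. every pair $(i,j)$ lies in some $A_z\times B_z$ with $\alpha_{iz}+\beta_{zj}\le K(r_{ij}+\eta)$.

The *size* of the cover is $\sum_z(|A_z|+|B_z|)$.

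**Proposition 3.2.** *Let $K$ be a constant. Suppose that $(K,\eta)$-covers can be computed in almost linear time whenever $u,v,\eta$ have bit length $\operatorname{poly}(L)$. Then an $\varepsilon$-solution can be computed in almost linear time.*

*Proof.* After enlarging $K$, we may assume that $K\geq 2$ is a power of two and that all labels are multiples of $\eta$. Choose $\eta\le\varepsilon/(K(K+2))$ and start with $u=v=0$.

In each round, compute a cover. Form the network with arcs $i\to z$ of cost $\alpha_{iz}$ and $z\to j$ of cost $\beta_{zj}$, capacities $U+1$, supplies $Ua_i$ and demands $Ub_j$. By (F2) we obtain an optimal flow of cost $UV$, and node potentials. No arc is saturated. The node potentials therefore give vectors $u',v'$ with
$$u_i'+v_j'\le\alpha_{iz}+\beta_{zj}\quad(i\in A_z,\ j\in B_z),\qquad \langle a,u'\rangle+\langle b,v'\rangle=V.$$

Pairing incoming and outgoing flow greedily at each hub yields a plan $M$ whose number of nonzero entries is at most the size of the cover. Let $g=W_p^p-\langle a,u\rangle-\langle b,v\rangle$. The two cover properties give
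$$g\le\langle r,M\rangle\le V\le K(g+\eta).\tag{1}$$

Now replace $u_i$ by $u_i+u_i'/K-\eta$ and $v_j$ by $v_j+v_j'/K$. Since $u_i'+v_j'\le K(r_{ij}+\eta)$, the new potentials are feasible. By (1), the new gap is
$$g-V/K+\eta\le(1-1/K)g+\eta.$$
After $O(L)$ rounds we have $g\le(K+1)\eta$. The plan of the next round then satisfies $\langle r,M\rangle\le K(K+2)\eta\le\varepsilon$.

It remains to bound the bit lengths. Arcs with a label above $K(4^p+\|u\|_\infty+\|v\|_\infty+1)$ may be deleted. The potentials then grow by a factor of at most $2^{O(L)}$ per round, and they remain multiples of $\eta/K$. Hence they have $O(L^2)$ bits throughout. ∎

## 4 Arbitrary Nodes on the 2-Sphere

**Theorem 4.1.** *Let $p\in\{1,2\}$. For arbitrary nodes on $\mathbb S^2$, an $\varepsilon$-solution can be computed in almost linear time.*

By Proposition 3.2, it suffices to construct covers. We merge equal nodes $y_j$, fix feasible potentials, and put
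$$G_{kj}(x)=\big(d(x,y_j)^p-v_j\big)-\big(d(x,y_k)^p-v_k\big).$$
Then
$$r_{ij}=G_{kj}(x_i)+r_{ik}.\tag{2}$$
The plan is to find reference indices $k$ for which $G_{kj}$ is essentially nonnegative on a simple region, and to approximate $G_{kj}$ there.

### 4.1 Blocks and Local Problems

Let $N_0=2^{5L}$ and $\gamma=\eta/(4N_0)$. Lower each $v_j$ by an independent uniform element of $\{0,1,\dots,N_0-1\}\,\eta/N_0$. With probability at least $1-n^3/N_0$, we then have
$$|G_{kj}(x_i)|\ge\gamma\qquad\text{for all }i\text{ and all }j\ne k.\tag{3}$$
The reduced costs increase by at most $\eta$. A $(K,\eta)$-cover for the new potentials is thus a $(2K,\eta)$-cover for the old ones, and we assume (3) from now on.

A *block* consists of index sets $A,B$, an index $k$ and numbers $\beta_j\ge0$ such that $G_{kj}(x_i)\le\beta_j$ on $A\times B$. It *serves* a pair $(i,j)\in A\times B$ if
$$\beta_j\le8\big(G_{kj}(x_i)+2\gamma\big).$$
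We turn a block into a hub by choosing $\alpha_i\in[r_{ik},r_{ik}+\gamma]$. By (2) and $r_{ik}\ge0$, a served pair satisfies $\alpha_i+\beta_j\le8r_{ij}+17\gamma$. Hence it suffices to find blocks that serve all pairs.

For $(\theta,s)\in[0,1)\times[0,1]$, let $x_k(\theta,s)$ be the point at distance $\pi s$ from $y_k$ in the direction $2\pi\theta$. We write $G_{kj}(\theta,s)$ for $G_{kj}(x_k(\theta,s))$. This function is $80$-Lipschitz in each variable. Along every *ray* $\theta=\text{const}$, it is concave for $p=2$ by (F1), and non-increasing for $p=1$ by the triangle inequality.

A *local problem* is a pair $(P,Q)$ of index sets, together with rational intervals $S_k\subset[0,1]$, $k\in Q$. For $p=2$, we use a single local problem with all indices and $S_k=[0,1]$.

For $p=1$, we have to stay away from the singularities of the cost. Put $\sigma(x,y)=\min\{|x-y|,|x+y|\}$. For each dyadic $w\in[\gamma/2,1]$, partition $\mathbb R^3$ into grid cubes of side $w/2$. A pair of cubes with centres $\xi,\zeta$ is *separated* if $99w\le\sigma(\xi,\zeta)\le201w$. It is *close* if $w=\gamma/2$ and $\sigma(\xi,\zeta)\le201w$. Every $(x_i,y_j)$ lies in a separated or a close pair, and each cube belongs to $O(1)$ such pairs. For a pair of cubes, let $P$ index the $x_i$ in the first cube and $Q$ the $y_j$ in the second. Both sets of nodes have geodesic diameter at most $2w$.

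- For a close pair, choose $k\in Q$ with maximal $v_k$ and put $\beta_j=v_k-v_j+\gamma$. Since $|G_{kj}-(v_k-v_j)|\le\gamma$, this block serves all of $P\times Q$.
- A separated pair is a local problem. Fix $i_0\in P$, put $t_k=d(x_{i_0},y_k)$, and choose $S_k$ with
$$[t_k-\tfrac52w,\,t_k+\tfrac52w]\subset\pi S_k\subset[t_k-3w,\,t_k+3w].$$

In both cases $p=1,2$, the sum of $|P|+|Q|$ over all local problems is $n\operatorname{poly}(L)$.

### 4.2 Geometry along Rays

Put $\lambda=\gamma/1024$, $T_0=[0,\lambda)$, and $T_m=[2^{m-1}\lambda,2^m\lambda)$ for $m\ge1$.

**Lemma 4.2.** *In a local problem, let $j,k\in Q$, fix $\theta$, and put $H(s)=G_{kj}(\theta,s)+\gamma$. Let $[a,b]\subset S_k$ with $H(a),H(b)\ge\gamma/4$, and let $s,s'\in[a,b]$. If $s-a,\,s'-a\in T_m$ and $b-s,\,b-s'\in T_{m'}$, then $H(s)\le4H(s')$.*

*Proof.* By concavity or monotonicity, $H\ge\gamma/4$ on $[a,b]$. If $m=0$ or $m'=0$, then $|H(s)-H(s')|\le80\lambda<\gamma/4$, which suffices. Let $m,m'\ge1$.

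For $p=2$, concavity and positivity give $H(s')\ge\frac{s'-a}{s-a}H(s)$ if $s'\le s$, and $H(s')\ge\frac{b-s'}{b-s}H(s)$ otherwise. Both ratios are at least $1/2$.

For $p=1$, let $x$ move along the ray within $S_k$, and put $t=d(x,y_k)$ and $t'=d(x,y_j)$. Since $\sin d(x,y)=|x-y|\,|x+y|/2\ge\sigma(x,y)/\sqrt2$, we have $\sin t_k\ge69w$. Both $\sin t$ and $\sin t'$ lie within $5w$ of $\sin t_k$. Let $\psi$ be the angle at $x$ of the triangle $x,y_k,y_j$. The law of cosines gives
$$1-\cos\psi=\frac{\cos(t-t')-\cos d(y_j,y_k)}{\sin t\,\sin t'}\le\frac{2w^2}{(64w)^2}<10^{-3}.$$
By the law of sines, $\sin\psi\,\sin t'$ is constant along the ray. Therefore
$$-H'=\pi(1-\cos\psi)=\frac{\pi\sin^2\psi}{1+\cos\psi}$$
varies by a factor of at most $(74/64)^2\cdot2/1.999<2$. We conclude that
$$H(s)\le H(b)+(b-s)\max|H'|\le H(b)+4(b-s')\min|H'|\le4H(s').\qquad∎$$

For an index set $R$ and $k\in R$, the open *Laguerre cell* is
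$$V_k=\{x\in\mathbb S^2: G_{kj}(x)>0\text{ for all }j\in R\setminus\{k\}\}.$$
On a ray meeting $V_k$, each set $\{G_{kj}>0\}$ is an interval. The intersection of these intervals is already determined by at most two indices $j$. The next lemma says that these two indices rarely change with $\theta$.

**Lemma 4.3.** *For almost every $v\in\mathbb R^R$, there are finite sets $E_k\subset[0,1)$, $k\in R$, with $\sum_k|E_k|\le8|R|$ and the following property. Let $I\subset[0,1)\setminus E_k$ be an interval such that some ray with $\theta\in I$ meets $V_k$. Then there is $J\subset R\setminus\{k\}$ with $|J|\le2$ such that*
$$\theta\in I\ \text{ and }\ G_{kj}(\theta,s)>0\ \text{ for all }j\in J\quad\Longrightarrow\quad x_k(\theta,s)\in V_k.$$

The proof is given in Appendix A.

### 4.3 Cells and Their Blocks

The algorithm works with approximations $\tilde G_{kj}(\theta,s)$ that satisfy $|\tilde G_{kj}-G_{kj}|\le\gamma/100$ and $\tilde G_{kk}=0$, and whose graphs are defined by formulas as in (F3). They are obtained as follows. Taylor expansion gives rational polynomials $T(\theta,s)$ and $C(z)$ of degree $\operatorname{poly}(L)$ that approximate $\langle x_k(\theta,s),y_j\rangle$ and $\cos z$ up to a prescribed error $\gamma'=2^{-\operatorname{poly}(L)}$. Let $\tilde\pi\in[\pi-\gamma',\pi]$ be rational. The number
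$$\min\{z\in[0,\tilde\pi]: z=\tilde\pi\ \text{ or }\ C(z)\le T(\theta,s)\}$$
is within $O(\sqrt{\gamma'})$ of $d(x_k(\theta,s),y_j)$, and $\tilde\pi s$ approximates the distance to $y_k$.

Fix a local problem $(P,Q)$. A *cell* is given by $k\in Q$, a set $J\subset Q\setminus\{k\}$ with $|J|\le2$, and a half-open dyadic interval $I$ of length at least $\lambda$. It is the set
$$\Delta=\{(\theta,s)\in I\times S_k:\ \tilde G_{kj}(\theta,s)\ge\gamma/2\ \text{ for all }j\in J\}.$$
An index $j\in Q$ *conflicts* with $\Delta$ if $\tilde G_{kj}<-\gamma/2$ somewhere on $\Delta$. By (F3), this can be tested in time $\operatorname{poly}(L)$.

For $i\in P$, we compute rational coordinates $(\theta_i,s_i)$ with $d(x_k(\theta_i,s_i),x_i)\le\gamma/10^4$. Then $s_i\in S_k$, and each $G_{kj}$ differs by at most $\gamma/100$ between the two points. We say that $i$ *lies in* $\Delta$ if $(\theta_i,s_i)\in\Delta$.

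**Lemma 4.4.** *Let $\emptyset\neq R\subset Q$. In time $(|P||R|+|R|^4)\operatorname{poly}(L)$, one can find $|R|\operatorname{poly}(L)$ cells that conflict with no index of $R$, and assign each $i\in P$ to one of them in which it lies.*

*Proof.* By (3), each $i$ has a computable *owner* $k\in R$ with $G_{kj}(x_i)\ge\gamma$ for all $j\in R\setminus\{k\}$.

For each $k$, start with $I=[0,1)$. Discard $I$ if it contains no $\theta_i$ of an index owned by $k$. Otherwise, test all $J\subset R\setminus\{k\}$ with $|J|\le2$. If one of the resulting cells has no conflict in $R$, accept it and assign to it all indices $i$ owned by $k$ with $\theta_i\in I$. These indices lie in the cell. If there is no such cell, bisect $I$.

An interval of length $\lambda$ is never bisected. Indeed, take an index $i$ owned by $k$ with $\theta_i\in I$, and let $J$ determine $V_k$ on the ray $\theta_i$. For $(\theta,s)\in\Delta$ and $j\in J$, we have
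$$G_{kj}(\theta_i,s)\ge\gamma/2-\gamma/100-80\lambda>0.$$
Hence $G_{kj}(\theta_i,s)\ge0$ for all $j\in R$, and so $\tilde G_{kj}(\theta,s)\ge-\gamma/2$.

To count the intervals, apply Lemma 4.3 to potentials within $\gamma/100$ of $v$. This perturbation is used only in the analysis. The perturbed functions differ from $\tilde G_{kj}$ by at most $3\gamma/100$, and $x_k(\theta_i,s_i)$ still belongs to the Laguerre cell of its owner. If an interval is not discarded and avoids $E_k$, the set $J$ from Lemma 4.3 therefore gives a cell without conflicts. So every bisected interval contains a point of $E_k$. In total, at most $8|R|\log_2(1/\lambda)$ intervals are bisected, and each interval requires $O(|R|^3)$ tests. ∎

**Lemma 4.5.** *Let $P_\Delta\subset P$ consist of indices lying in a cell $\Delta$, and let $Q'\subset Q$ consist of indices not conflicting with $\Delta$. Blocks serving all of $P_\Delta\times Q'$ can be computed in time $(|P_\Delta|+|Q'|)\operatorname{poly}(L)$.*

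*Proof.* Let $a(\theta)$ and $b(\theta)$ be the infimum and the supremum of $\{s:(\theta,s)\in\Delta\}$. We partition $\Delta$ into the $\operatorname{poly}(L)$ sets
$$\Delta_{mm'}=\{(\theta,s)\in\Delta:\ s-a(\theta)\in T_m,\ b(\theta)-s\in T_{m'}\}$$
and treat each of them separately. For $j\in Q'$ and integers $0\le t\le\operatorname{poly}(L)$, put
$$\Theta_{jt}=\{\theta:\ \tilde G_{kj}(\theta,s)+\gamma\le2^t\gamma\ \text{ for some }s\text{ with }(\theta,s)\in\Delta_{mm'}\}.$$
By (F3), this is a computable union of $\operatorname{poly}(L)$ intervals.

Since $j$ does not conflict with $\Delta$, Lemma 4.2 applies on $[a(\theta),b(\theta)]$. If $(\theta_i,s_i)\in\Delta_{mm'}$ and $\theta_i\in\Theta_{jt}$, it yields
$$G_{kj}(x_i)\le4(2^t\gamma+\gamma/100)-\gamma+\gamma/100\le2^{t+2}\gamma.\tag{4}$$
Conversely, given such an index $i$ and any $j\in Q'$, let $t\ge0$ be minimal with $\tilde G_{kj}(\theta_i,s_i)+\gamma\le2^t\gamma$. Then $\theta_i\in\Theta_{jt}$. Since $\tilde G_{kj}+\gamma\ge\gamma/2$ on $\Delta$, we also have
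$$2^{t+2}\gamma\le8\big(\tilde G_{kj}(\theta_i,s_i)+\gamma\big)\le8\big(G_{kj}(x_i)+2\gamma\big).\tag{5}$$

Sort the indices in $\Delta_{mm'}$ by $\theta_i$ and build a balanced binary tree on them. For each $t$, every tree node defines a block, whose set $A$ consists of the indices below the node. Each interval of $\Theta_{jt}$ corresponds to $O(\log n)$ tree nodes. We add $j$ to their sets $B$, with $\beta_j=2^{t+2}\gamma$. By (4) these are blocks, and by (5) they serve all pairs. ∎

### 4.4 Recursion

*Proof of Theorem 4.1.* Put $\rho=\lceil n^\delta\rceil$. We process each local problem $(P,Q)$ recursively, keeping the intervals $S_k$ fixed.

If $|Q|\le\rho$, we output for each $j\in Q$ the block with $A=P$, $B=\{j\}$, $k=j$ and $\beta_j=0$. Otherwise we proceed in three steps.

1. Draw a set $R$ of $\rho L'$ independent uniform samples from $Q$, where $L'=\operatorname{poly}(L)$ is specified below.
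2. Apply Lemma 4.4. For each resulting cell $\Delta$, compute the set $P_\Delta$ of assigned indices and the set $Q_\Delta$ of conflicting indices.
3. Apply Lemma 4.5 to $(P_\Delta,Q\setminus Q_\Delta)$, and recurse on $(P_\Delta,Q_\Delta)$.

There are at most $2^{\operatorname{poly}(L)}$ possible cells, and this family does not depend on $R$. A fixed cell with more than $|Q|/\rho$ conflicts has none in $R$ with probability at most $e^{-L'}$. For a sufficiently large $L'=\operatorname{poly}(L)$, a union bound shows that, with the required probability, $|Q_\Delta|\le|Q|/\rho$ in all calls. The recursion then has depth at most $\lceil1/\delta\rceil$, and every pair is served.

A call creates $\rho\operatorname{poly}(L)$ cells. Hence the sum of the sizes $|Q|$ grows by a factor $\operatorname{poly}(L)$ per level, while the sum of the sizes $|P|$ does not grow. A call takes time $(|P|+|Q|)\rho^3\operatorname{poly}(L)$. The total time is $n^{1+3\delta}L^{O(1/\delta)}$. Since $\delta$ is arbitrary, Proposition 3.2 completes the proof. ∎

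**Corollary 4.6.** *For $t\in[0,1]$, a measure $\omega$ on $\mathbb S^2$ that minimizes $(1-t)W_2^2(\mu,\omega)+tW_2^2(\omega,\nu)$ up to $\varepsilon$ can be computed in almost linear time.*

*Proof.* By the triangle inequality, the minimum is at least $t(1-t)W_2^2(\mu,\nu)$. Take an $\varepsilon$-solution and place the mass $M_{ij}$ at parameter $t$ on a shortest geodesic from $x_i$ to $y_j$. The value of this measure is at most $t(1-t)(W_2^2(\mu,\nu)+\varepsilon)$. Rounding its nodes to $O(L)$ bits costs at most $\varepsilon/2$. ∎

## 5 Spread Nodes in All Dimensions

We call the nodes on $\mathbb S^D$ *$\kappa$-spread* if every ball of radius $\rho\ge n^{-1/D}$ contains at most $\kappa n\rho^D$ of the $x_i$ and at most $\kappa n\rho^D$ of the $y_j$. Quasi-uniform meshes have $\kappa=O(1)$. Independent samples from bounded densities have $\kappa=O(\log n)$ with high probability. The weights remain arbitrary.

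**Theorem 5.1.** *Let $p>1$ and $D\ge2$. For $\kappa$-spread nodes on $\mathbb S^D$ with $\kappa\le\operatorname{poly}(L)$, an $\varepsilon$-solution can be computed in almost linear time.*

Here the hubs are approximate midpoints of transport paths. Put $\varphi(t)=2^{p-1}t^p$ and
$$H_{ij}(z)=\varphi(d(x_i,z))+\varphi(d(z,y_j))-u_i-v_j .$$
By convexity, $H_{ij}(z)\ge r_{ij}\ge0$, and $H_{ij}(z)=r_{ij}$ at midpoints $z$ of $x_i$ and $y_j$. For a length scale $\ell>0$, we write $\bar H_{ij}=\ell^{2-p}H_{ij}$.

**Lemma 5.2.** *There is a constant $C_0$, depending only on $p$, with the following properties. Let the distances of $x_i,x_{i'},y_j$ from $z$ lie in $[5\ell/16,19\ell/16]$.*

1. *If $d(z,z')\le\ell/4$, then $\bar H_{ij}(z')^{1/2}\le\bar H_{ij}(z)^{1/2}+C_0^{1/2}d(z,z')$.*
2. *If $\bar H_{ij}(z)$ and $\bar H_{i'j}(z)$ are at most $5C_0h^2$, then $d(x_i,x_{i'})=O(h)$. The same holds with the roles of $x$ and $y$ exchanged.*

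*Proof.* Write $x_i=\exp_z\xi$ and $y_j=\exp_z\zeta$ with $\xi,\zeta$ of minimal length. The map $\exp_z$ is 1-Lipschitz, so
$$0\le\bar H_{ij}(\exp_zq)\le e(q):=\ell^{2-p}\big(\varphi(|\xi-q|)+\varphi(|\zeta-q|)-u_i-v_j\big),$$
and $e(0)=\bar H_{ij}(z)$. For $|q|\le\ell/4$, both norms lie in $[\ell/16,2\ell]$. Put $g=\nabla e(0)$. For a suitable $C_0$, we thus have $|g|\le C_0\ell/2$ and
$$e(q)\le e(0)+\langle g,q\rangle+C_0|q|^2\qquad(|q|\le\ell/4).$$
The choice $q=-g/(2C_0)$ gives $|g|^2\le4C_0e(0)$. Inserting this bound proves the first claim.

Next, $g=-\Phi(\xi)-\Phi(\zeta)$ with $\Phi(\xi)=p2^{p-1}\ell^{2-p}|\xi|^{p-2}\xi$. On the annulus in question, $\Phi$ is bi-Lipschitz with constants depending only on $p$. Under the hypothesis of the second claim, $|g|=O(h)$ for both pairs. Hence $|\xi-\xi'|=O(h)$, where $\xi'$ corresponds to $x_{i'}$, and the claim follows. ∎

*Proof of Theorem 5.1.* Let $h_*$ be the largest power of two not exceeding $n^{-1/D}$. For dyadic $h\ge h_*$, let $Z_h$ be a net of $O(h^{-D})$ points with covering radius at most $h$ and with $O(1)$ points in each ball of radius $h$. Normalized grids on the faces of a cube have these properties. Each $z\in Z_h$ receives a parent in $Z_{2h}$ at distance at most $2h$.

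Pairs with $d(x_i,y_j)<32h_*$ are found by bucketing, and there are $O(\kappa n)$ of them. Each gets its own hub, with labels $\alpha\in[r_{ij},r_{ij}+\eta]$ and $\beta=0$. We treat the pairs with $d(x_i,y_j)\in[\ell,2\ell]$ separately for each dyadic $\ell\in[32h_*,2]$. Put $h_1=\ell/32$.

*Construction.* For $z\in Z_{h_1}$, choose lists $A_z,B_z$ that contain all nodes whose distance from $z$ lies in $[\ell/2-3h_1,\ell+3h_1]$, and only nodes whose distance lies in $[\ell/2-4h_1,\ell+4h_1]$.

For $z\in Z_h$ with $h_*\le h<h_1$, we filter the lists of the parent. Since $H_{ij}(z)$ is the sum of a function of $i$ and a function of $j$, a minimizing pair $(i_0,j_0)$ in these lists can be found in linear time, up to any error $2^{-\operatorname{poly}(L)}$. We keep $i$ if $\bar H_{ij_0}(z)\le\frac92C_0h^2$, and we drop it if $\bar H_{ij_0}(z)>5C_0h^2$. In between, either decision is allowed. The indices $j$ are filtered in the same way with $i_0$. In particular, a pair from the parent's lists with $\bar H_{ij}(z)\le4C_0h^2$ survives.

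Each $z$ becomes a hub. By the additive structure of $H_{ij}(z)\geq 0$, its nonnegative labels can be chosen with
$$H_{ij}(z)\le\alpha_{iz}+\beta_{zj}\le H_{ij}(z)+\eta .$$
In addition, for $z\in Z_{h_*}$, every pair in $A_z\times B_z$ gets its own hub. The first cover property holds because $H_{ij}(z)\ge r_{ij}$.

*Size.* Every $z$ is within $2h_1$ of its ancestor in $Z_{h_1}$, so Lemma 5.2 applies to its lists. By the second claim of the lemma, the nodes of each list at a level $h<h_1$ lie in a ball of radius $O(h)$. For $h=h_1$ this holds by construction. Each list therefore has $O(\kappa nh^D)$ entries, and each level has total size $O(\kappa n)$. The additional hubs at level $h_*$ number $O(\kappa^2n)$. Since every parent has $O(1)$ children, the total time is $\kappa^2n\operatorname{poly}(L)$.

*Second cover property.* Let $m$ be a midpoint of $x_i$ and $y_j$, and put $\bar r=\ell^{2-p}r_{ij}$.

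If $\bar r>C_0h_1^2$, take $z\in Z_{h_1}$ within $h_1$ of $m$. Its lists contain the pair, and Lemma 5.2 gives $\bar H_{ij}(z)\le4\bar r$.

Otherwise, let $h\in[h_*,h_1]$ be the smallest dyadic number with $\bar r\le C_0h^2$, and take $z\in Z_h$ within $h$ of $m$. Lemma 5.2 gives $\bar H_{ij}(z)^{1/2}\le2C_0^{1/2}h$. Passing to the parent adds at most $2C_0^{1/2}h$, so the same bound holds there with $2h$ in place of $h$. By induction, it holds for all ancestors at their respective levels. The ancestor in $Z_{h_1}$ is within $3h_1$ of $m$ and thus lists the pair. Consequently, the pair survives down to $z$. If $h=h_*$, it has its own hub. If $h>h_*$, then $\bar H_{ij}(z)\le4C_0h^2<16\bar r$.

We have constructed a $(16,\eta)$-cover, and Proposition 3.2 applies. ∎

## 6 Complexity of Spherical Sliced Wasserstein Distances

The *3SUM hypothesis* states that, for every $\delta>0$, no randomized algorithm decides in time $O(n^{2-\delta})$ whether three sets of $n$ integers in $[-n^4,n^4]$ contain elements, one from each set, that sum to zero [20, 23].

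**Theorem 6.1.** *Assume the 3SUM hypothesis. Consider either $\mathrm{VSW}_p$ with $p\ge1$, or $\mathrm{SSW}_p$ with $p\in\{1,2\}$. There is a constant $C$ such that, for every $\delta>0$, no randomized algorithm evaluates this distance for $n$-point measures with $O(\log n)$-bit data up to an additive error $n^{-C}$ in time $O(n^{2-\delta})$. For $\mathrm{VSW}_p$, this holds even for measures that are even in $\xi_3$.*

Together with Theorem 4.1, this separates the true and the sliced distances for $p\in\{1,2\}$ by a factor $n^{1-o(1)}$.

We first work in the plane. For measures of equal mass on $\mathbb R^2$, put
$$S_p(\mu,\nu)=\int_{\mathbb T}W_p^p\big((\mathcal S_\psi)_\#\mu,(\mathcal S_\psi)_\#\nu\big)\,\mathrm d\psi .$$
This quantity is homogeneous of degree one in the mass.

**Proposition 6.2.** *For every $p\geq1$, a 3SUM instance can be decided from seven values of $S_p$, each known up to an error $n^{-O(1)}$. The measures involved are uniform on $O(n)$ points of the disc $|q|\le2$ with $O(\log n)$-bit coordinates.*

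*Proof.* After doubling two of the sets and negating the third, we have to decide whether $a_1+a_3=2a_2$ for some $a_k\in A_k\subset[-N,N]\cap\mathbb Z$, where $N=2n^4$. Put $\tau=1/(100N)$.

To $a\in A_k$ we assign the point $q=(a/N,k-2)$ and its partner $q+(\tau,0)$. For $k=1,3$, let $\mu_k$ be the sum of unit masses at the points and $\nu_k$ the sum of unit masses at the partners. For $k=2$, we exchange the two roles. Define
$$\Xi=\sum_{\emptyset\ne I\subset\{1,2,3\}}(-1)^{|I|+1}\,S_p\Big(\sum_{k\in I}\mu_k,\ \sum_{k\in I}\nu_k\Big).$$

For measures of equal mass on the line with distribution functions $F,G$, the monotone coupling gives, for $p>1$,
$$W_p^p=p(p-1)\iint_{s<t}\big[(F(s)-G(t))_++(G(s)-F(t))_+\big](t-s)^{p-2}\,\mathrm ds\,\mathrm dt .$$
For $p=1$, the bracket is integrated over $s=t$ instead.

Fix $\psi$, and put $D_k=F_k(s)-G_k(t)$ for the projections of $\mu_k,\nu_k$. In $\Xi$, the first term of the bracket becomes
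$$\chi=\sum_k(D_k)_+-\sum_{k<l}(D_k+D_l)_++(D_1+D_2+D_3)_+ .$$
The second term is treated symmetrically. Since $x_+=(|x|+x)/2$, Hlawka's inequality for real numbers says that $\chi\ge0$. Moreover, $\chi\ne0$ requires that all $D_k$ are nonzero and that one of them is positive.

Suppose that $\chi\ne0$. A point and its partner project to within $\tau$ of each other. A positive $D_k$ therefore forces $t-s\le\tau$. As all $D_k$ are nonzero, each class then contains a point $q_k$ with $|\mathcal S_\psi(q_k)-s|\le2\tau$. From $|\mathcal S_\psi(q_3-q_1)|\le4\tau$ we get $|\sin\psi|\le|\cos\psi|+2\tau$, and hence $|\cos\psi|\ge1/2$. From $|\mathcal S_\psi(q_1+q_3-2q_2)|\le8\tau$ we then get
$$|a_1+a_3-2a_2|\le16\tau N<1 .$$
Thus $\Xi=0$ if the instance has no solution.

Now suppose that $q_2=(q_1+q_3)/2$. The line through these points has a normal direction $\psi_0$ with $\cos\psi_0\ge1/\sqrt2$. Let $|\psi-\psi_0|\le\tau/100$. The three projections then lie within $\tau/50$ of $X=\mathcal S_\psi(q_2)$. Each partner is shifted by at least $0.7\tau$, and distinct points of one class project at least $70\tau$ apart. For $X+\tau/10\le s\le t\le X+\tau/2$, we therefore have $(D_1,D_2,D_3)=(1,-1,1)$ and $\chi=1$. Since $\chi\ge0$ everywhere,
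$$\Xi\ge\frac{\tau}{50}\Big(\frac{2\tau}5\Big)^p .$$
The two cases are separated by a gap $n^{-O(1)}$. Normalizing the masses changes the required accuracy by a factor $O(n)$. ∎

To pass to the sphere, we shrink the configuration into a small cap. For $0<\sigma\le1/100$, let $\mu^\sigma$ be the image of $\mu$ under $q\mapsto(\sigma q,1)/|(\sigma q,1)|$.

**Lemma 6.3.** *For probability measures $\mu,\nu$ on the disc $|q|\le2$, the following hold with constants independent of $\mu$ and $\nu$:*
$$\sigma^{-p}\,\mathrm{VSW}_p^p(\mu^\sigma,\nu^\sigma)=S_p(\mu,\nu)+O(\sigma^2),$$
$$\sigma^{-1}\,\mathrm{SSW}_1(\mu^\sigma,\nu^\sigma)=\pi S_1(\mu,\nu)+O(\sigma\log(1/\sigma)),$$
$$(\sigma/2)^{-2}\,\mathrm{SSW}_2^2(\mu^{\sigma/2},\nu^{\sigma/2})-\sigma^{-2}\,\mathrm{SSW}_2^2(\mu^\sigma,\nu^\sigma)=2\log2\cdot S_2(\mu,\nu)+O(\sqrt\sigma).$$

The proof is given in Appendix B.

*Proof of Theorem 6.1.* Take $\sigma=n^{-C'}$ with a large integer $C'$. By Lemma 6.3, at most two evaluations of the spherical distance with accuracy $n^{-C}$ determine $S_p$ with the accuracy required in Proposition 6.2. Symmetrizing the measures in $\xi_3$ does not change $\mathrm{VSW}_p$. An algorithm with running time $O(n^{2-\delta})$ would thus solve 3SUM in time $O(n^{2-\delta})$. ∎

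## Appendix A. Proof of Lemma 4.3

The functions $f_j=d(\cdot,y_j)^p-v_j$, $j\in R$, are smooth outside the finite set $Z=\{\pm y_j:j\in R\}$. By Sard's theorem, almost every $v$ has the following properties.

- No two of the $f_j$ agree at a point of $Z$.
- For distinct indices, zero is a regular value of $f_j-f_k$ and of $(f_j-f_k,\,f_l-f_k)$.
- No four of the $f_j$ agree at any point.

The set $\Gamma$ on which $\min_jf_j$ is attained at least twice is then an embedded finite cubic graph, together with disjoint simple closed curves.

Each $V_k$ is connected or empty. For $p=1$, it is star-shaped about $y_k$. For $p=2$, it is the image of a convex set under $\exp_{y_k}$, by (F1). Hence $\Gamma$ has at most $|R|$ faces. By Euler's formula it has at most $2|R|$ vertices, and each vertex borders three cells.

The directions whose rays meet $V_k$ form the empty set, an open arc, or the whole circle. Let $E_k$ consist of the at most two endpoints of this set and the directions of the vertices on $\partial V_k$. Then $\sum_k|E_k|\le8|R|$.

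Let $I$ be as in the lemma. Every ray with $\theta\in I$ meets $V_k$ in a nonempty interval with endpoints $s^-(\theta)<s^+(\theta)$. If $-y_k\in V_k$, all these intervals contain $s=1$, and no index is needed for the upper end.

Otherwise $s^+(\theta)<1$, and $x_k(\theta,s^+(\theta))$ is a point of $\Gamma$ that is not a vertex. Exactly one function $G_{kj}$ with $j\neq k$ vanishes there; call its index $j^+(\theta)$. The radial derivative of this function at that point is negative. For $p=2$, this follows from concavity. For $p=1$, the radial derivative is $\pi(\cos\psi-1)$ with $\psi$ as in Lemma 4.2. It vanishes only if the gradient vanishes, which is excluded.

By the implicit function theorem, $j^+$ is locally constant and hence constant on $I$. By concavity or monotonicity, $G_{kj^+}(\theta,s)\le0$ for $s\ge s^+(\theta)$.

The lower end needs an index only if $y_k\notin V_k$, which occurs only for $p=2$. In that case the same argument gives an index $j^-$. The set $J$ of the indices obtained has the required property. ∎

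## Appendix B. Proof of Lemma 6.3

The first identity holds because the equatorial projection of the image of $q$ is $\sigma q+O(\sigma^3)$.

For the semicircular distance, antipodal zeniths give equal costs. It thus suffices to consider $z=(e\sin t,\cos t)$ with $e=(\cos\psi,\sin\psi)$ and $0<t\le\pi/2$. In the tangent basis $(-e\cos t,\sin t)$, $(e^\perp,0)$, the azimuth of the image of $q$ is
$$\arg\big(\sigma^{-1}\sin t-\langle q,e\rangle\cos t+\mathrm i\langle q,e^\perp\rangle\big).$$
For $r>0$ and $c\in[0,1]$, let $g(r,c)$ be the integral over $\psi\in\mathbb T$ of the circular cost $W_p^p$ between the images of $\mu$ and $\nu$ under $q\mapsto\arg(r-c\langle q,e\rangle+\mathrm i\langle q,e^\perp\rangle)$. Then
$$\mathrm{SSW}_p^p(\mu^\sigma,\nu^\sigma)=2\int_0^{\pi/2}g(\sigma^{-1}\sin t,\cos t)\sin t\,\mathrm dt.\tag{6}$$

The function $g$ is bounded. For $r\ge4$, all angles lie in $[-\pi/4,\pi/4]$ and equal $\langle q,e^\perp\rangle/r+O(r^{-2})$. Writing $S_p=S_p(\mu,\nu)$, we obtain
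$$g(r,c)=r^{-p}\big(S_p+O(1/r)\big)\qquad(r\ge4).\tag{7}$$
For $p=1$, we insert (7) into (6). The range $\sin t<4\sigma$ contributes $O(\sigma^2)$, and the second identity follows.

Let $p=2$. Stretching one coordinate axis by the factor $1/c$ distorts angles by a factor between $c$ and $1/c$. Hence
$$g(r,c)=g(r/c,1)\big(1+O(1-c)\big)\qquad(c\ge1/2).$$
Put $\varrho=\sqrt\sigma$ and split (6) at $t_0=\arctan\varrho$. Below $t_0$ we substitute $r=\sigma^{-1}\tan t$, and above $t_0$ we use (7). This gives
$$\sigma^{-2}\,\mathrm{SSW}_2^2(\mu^\sigma,\nu^\sigma)=2\int_0^{\varrho/\sigma}g(r,1)\,r\,\mathrm dr+2S_2\int_{t_0}^{\pi/2}\frac{\mathrm dt}{\sin t}+O\big(\varrho^2\log(1/\sigma)+\sigma/\varrho\big).$$
The same formula holds with $\sigma/2$ in place of $\sigma$ and the same $\varrho$. By (7), the difference of the two expressions is
$$2\int_{\varrho/\sigma}^{2\varrho/\sigma}g(r,1)\,r\,\mathrm dr+O(\sqrt\sigma)=2\log2\cdot S_2+O(\sqrt\sigma).\qquad∎$$
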